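\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\mt}{\mathfrak{mt}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
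\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\unif}{\mathrm{unif}}
\renewcommand{\tilde}{\widetilde}

\begin{document}

\title[Andr\'e--Pink--Zannier for nearly algebraic sets]{The Andr\'e--Pink--Zannier problem for nearly algebraic subsets of the universal family of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a strengthening of the Andr\'e--Pink--Zannier conjecture for the universal family of abelian varieties $\fA_g$, in which algebraic equations are replaced by nearly holomorphic ones. Let $\fA_g^\sharp$ be the universal vector extension of $\fA_g$, enriched with the splittings of the Hodge filtration. Generalized Hecke orbits, and more generally hybrid orbits, lift to $\fA_g^\sharp$. We show that the Zariski closure of any subset of a lifted orbit is a finite union of weakly special subvarieties. There is no condition on dimensions or on fields of definition. The Andr\'e--Pink--Zannier conjecture and the mixed hybrid conjecture for $\fA_g$ follow by projection.
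\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $[\pi]\colon\fA_g\to\cA_g$ be the universal family of principally polarized complex abelian varieties of dimension $g$, with a fixed even level at least $4$. The \textbf{weakly special subvarieties} of this mixed Shimura variety were defined by Pink \cite{Pink}. Gao \cite[Proposition~1.1]{GaoAPZ} described them geometrically: over a totally geodesic subvariety of $\cA_g$, one moves an abelian subscheme by a torsion section and by a constant section. They are the subject of the Andr\'e--Pink--Zannier conjecture.

\begin{conj}\label{APZ}
An irreducible subvariety $Y$ of $\fA_g$ which meets the generalized Hecke orbit of a point $s\in\fA_g$ in a Zariski dense set is weakly special.
\end{conj}

Building on the work of Orr \cite{Orr}, Gao \cite[Theorems~1.5 and~1.6]{GaoAPZ} proved three cases: $Y$ is a curve; $s$ is torsion and $\dim[\pi]Y\le1$; $s$ is torsion on a CM fiber. Dill \cite{DillCurves} obtained further results by Vojta's method. Richard and Yafaev proved the conjecture for pure Shimura varieties of abelian type \cite{RY}. In \cite{RYmixed} they treated torsion points of $\fA_g$ and formulated a mixed hybrid conjecture, which also contains the Andr\'e--Oort conjecture. Very recently Richard \cite{Richard} proved that conjecture, and so Conjecture~\ref{APZ}, for subvarieties defined over $\Qb$.

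We use the following form of the orbits in question. Fix a complex abelian variety $A$. Call an abelian variety \textbf{$A$-hybrid} if each of its simple factors is CM or isogenous to a factor of $A$.

\begin{defn}\label{Hybrid}
Let $\Lambda\subset A$ be a finitely generated subgroup. The \textbf{hybrid orbit} of $(A,\Lambda)$ is the set $\Sigma$ of all $t\in\fA_g$ such that the fiber $B$ through $t$ is $A$-hybrid and a positive multiple of $t$ lies in the group $\Hom(A,B)\Lambda$.
\end{defn}

Every generalized Hecke orbit lies in such a set \cite[Corollary~4.5]{GaoAPZ}, and so does every orbit in the sense of \cite[Definition~1.2]{Richard}. The results above concern algebraic relations satisfied by points of $\Sigma$. Our aim is to determine the relations of a larger class.

\subsection{Nearly algebraic sets}
An abelian variety $B$ has a universal vector extension
\[
0\to F_B\to B^\natural\to B\to0,\qquad B^\natural=H_1(B,\C)/H_1(B,\Z).
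\]
A \textbf{splitting} of $B$ is an idempotent endomorphism of $\Lie B^\natural=H_1(B,\C)$ with kernel $F_B$. Let $\fA_g^\sharp$ be the algebraic variety of triples $t=(B,t^\natural,\nu)$, where $B\in\cA_g$, $t^\natural\in B^\natural$, and $\nu$ is a splitting of $B$ with Lagrangian image. The natural map
\[
q\colon\fA_g^\sharp\to\fA_g
\]
is an affine bundle. It has a real analytic section $\kappa$: lift a point of $B$ to the maximal compact subgroup of $B^\natural$, and take the splitting $\mu_B$ with image $\overline{F_B}$.

We call $Y\subset\fA_g$ \textbf{nearly algebraic} if $Y=\kappa^{-1}(Y^\sharp)$ for a Zariski closed subset $Y^\sharp$ of $\fA_g^\sharp$. Every subvariety $Y$ is nearly algebraic, with $Y^\sharp=q^{-1}(Y)$. For $g=1$ the equations may involve, besides modular forms, $\wp$ and $\wp'$, the non-holomorphic functions
\[
E_2^*(\tau)=E_2(\tau)-\frac{3}{\pi\operatorname{Im}\tau},\qquad
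\zeta^*(a+b\tau)=\zeta(a+b\tau)-a\eta_1-b\eta_2\quad(a,b\in\R).
\]

\begin{thm}\label{MainNearly}
Let $Y\subset\fA_g$ be nearly algebraic and let $\Sigma$ be a hybrid orbit. Then $Y\cap\Sigma$ is contained in a finite union of weakly special subvarieties of $\fA_g$, each of which is contained in $Y$.
\end{thm}

The case where $Y$ is algebraic is Conjecture~\ref{APZ} in full, together with Richard's theorem for $\fA_g$, over $\C$. For non-holomorphic equations the closest earlier results known to us are the Andr\'e--Oort theorem of Spence \cite{Spence} for a modular function built from $E_2^*$, and the Manin--Mumford theorem of Jones and Schmidt \cite{JS} for the maximal compact subgroup of the universal vector extension of a product of elliptic curves.

\subsection{Arbitrary lifts}
The section $\kappa$ is only one way to lift $\Sigma$. Write $\mt(A)$ for the Lie algebra of the Mumford--Tate group of $A$.

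\begin{defn}\label{Datum}
A finitely generated subgroup $\Lambda\subset A^\natural$ is \textbf{admissible} if $\End(A)\Lambda\cap F_A=0$. An \textbf{orbit datum} is a triple $(A,\Lambda,\nu_A)$, where $\Lambda$ is admissible and $\nu_A$ is a splitting of $A$ lying in $\mt(A)_\C$. Its \textbf{lifted orbit} $\Sigma^\sharp$ is the set of all $(B,t^\natural,\nu)\in\fA_g^\sharp$ such that
\begin{enumerate}
\item $B$ is $A$-hybrid;
\item $t^\natural$ lies in $\Lambda_B:=\{u\in B^\natural\mid nu\in\Hom(A,B)\Lambda\text{ for some }n\ge1\}$;
\item $\nu_A\oplus\nu$ commutes with $\End(A\times B)$.
\end{enumerate}
\end{defn}

Weakly special subvarieties of $\fA_g^\sharp$ are defined in \S\ref{SecWS}. Each of them maps onto a weakly special subvariety $W$ of $\fA_g$ and has dimension $2\dim W$. Our main result is the following.

\begin{thm}\label{Main}
Let $\Sigma^\sharp$ be the lifted orbit of an orbit datum, and let $Y$ be an irreducible subvariety of $\fA_g^\sharp$. If $Y\cap\Sigma^\sharp$ is Zariski dense in $Y$, then $Y$ is weakly special.
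\end{thm}

Admissibility cannot be dropped (\S\ref{SecVariants}). The theorem is ineffective, and we do not treat mixed Shimura varieties with a weight $-2$ part or with a base of non-abelian type.

We follow the Pila--Zannier strategy, as do \cite{Orr,GaoAPZ,Richard}, with three changes. First, no bound for N\'eron--Tate heights in the family is needed. All Galois conjugates of a point are sent by small homomorphisms to a single point of a power of $A^\natural$, and that point enters the counting theorem as a real parameter. Second, the induction uses slices inside $\fA_g^\sharp$ instead of quotient Shimura varieties, so the estimates of Masser and W\"ustholz remain available. Third, the points of bounded degree lie in groups $B^\natural$, to which Faltings' theorem does not apply, and we run Vojta's method there.

\subsection*{Structure of the paper}
We uniformize $\fA_g^\sharp$ in \S\ref{SecUniv}. Weakly special subvarieties and the Ax--Lindemann theorem occupy \S\ref{SecWS}. In \S\ref{SecOrbit} we show that slices of lifted orbits lie in lifted orbits. The degrees of the relevant points are bounded in \S\ref{SecDioph}, and a single fiber is handled in \S\ref{SecFiber}. Theorem~\ref{Main} is proved in \S\ref{SecEnd}, and Theorem~\ref{MainNearly} is deduced in \S\ref{SecVariants}. Subvarieties are closed, and ``definable'' refers to $\R_{\mathrm{an},\exp}$.

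\section{Universal family and splittings}\label{SecUniv}

\subsection{Vector extensions and splittings}\label{Splittings}
The functor $B\mapsto B^\natural$ is exact. The torsion subgroup of $B^\natural$ is Zariski dense and maps bijectively to that of $B$. Every regular function on $B^\natural$ is constant \cite{Brion}.

The splittings of $B$ are the operators $\mu_B+\xi$ with $[\mu_B,\xi]=-\xi$. For such a $\xi$ we have $\mu_B+\xi=e^\xi\mu_Be^{-\xi}$. The algebra $\mt(B)$ is the smallest $\Q$-Lie subalgebra of $\End H_1(B,\Q)$ whose complexification contains $\mu_B$. It is reductive, it commutes with $\End(B)$, and it is commutative exactly when $B$ is CM.

\begin{lemma}\label{MT}
Let $\rho$ be a representation of $\mt(B)$ on $H_1(B',\Q)$ with $\rho(\mu_B)=\mu_{B'}$. Then $\rho(\mt(B))=\mt(B')$, and $\rho$ maps the splittings in $\mt(B)_\C$ onto the splittings in $\mt(B')_\C$.
\end{lemma}

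\begin{proof}
The first claim follows from the minimality of both algebras. The second holds because $\operatorname{ad}\mu_B$ is semisimple, so that $\rho$ is onto on $(-1)$-eigenspaces.
\end{proof}

\subsection{Uniformization}
Let $V=\Q^{2g}$ with its standard symplectic form, let $P=V\rtimes\GSp_{2g}$, and let $\Gamma=\Z^{2g}\rtimes\Gamma_G$, where $\Gamma_G$ is the principal congruence subgroup of our level. A point $x$ of the Siegel space $\HH_g$ gives a Hodge structure on $V$, with $F_x\subset V_\C$ and $\mu_x$ as above. Let $\HH_g^\sharp$ be the set of idempotents in $\Lie\GSp_{2g}(\C)$ with kernel $F_x$ for some $x\in\HH_g$. Put
\[
\cX=V_\R\times\HH_g,\qquad\cX^\sharp=V_\C\times\HH_g^\sharp.
\]
Then $\fA_g=\Gamma\backslash\cX$ and $\fA_g^\sharp=\Gamma\backslash\cX^\sharp$. We write $\unif$ for both quotient maps. The maps $q$ and $\kappa$ lift to the $P(\R)^+$-equivariant maps
\[
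q(v,\nu)=(v_\R,x),\qquad\kappa(v,x)=(v,\mu_x),
\]
where $F_x=\ker\nu$ and $v_\R$ is the projection of $v$ to $V_\R$ along $F_x$.

The space $\cX$ is open in the variety $\check\cX$ of pairs $(F,\,v\bmod F)$ with $F$ Lagrangian. The space $\cX^\sharp$ is open in the product $\check\cX^\sharp$ of $V_\C$ and the conjugacy class of $\mu_x$. The map $q$ extends to a $P(\C)$-equivariant morphism $\check\cX^\sharp\to\check\cX$.

\subsection{The period torsor}
The affine action of $P$ on $V$ gives a representation on $V\oplus\Q$. With the Hodge filtration $F_x+\C(v,1)$ at $(v,x)$, it defines an admissible variation of mixed Hodge structure on $\fA_g$. Up to sign this is the realization of the universal $1$-motive $[\Z\to B]$. Let $\cH$ be its de Rham bundle. A lift of a point of $B$ to $B^\natural$ is the same as a vector of $F^0\cH$ above $1$, and this identification is algebraic \cite[\S10.1]{Deligne}.

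The bundle of $P$-frames of $\cH$ is the algebraic variety
\[
\cP=\Gamma\backslash(\cX\times P(\C)).
\]
Its \textbf{leaves} are the images of the sets $\cX\times\{p\}$. Transport of structure along a frame gives two algebraic morphisms
\begin{equation}\label{Frames}
\begin{aligned}
\beta&\colon\cP\to\check\cX,&[y,p]&\mapsto p^{-1}y,\\
\varepsilon&\colon\check\cX^\sharp\times_{\check\cX}\cP\to\fA_g^\sharp,&(c,[y,p])&\mapsto\unif(pc).
\end{aligned}
\end{equation}

Let $\cF_G\subset\HH_g$ be a finite union of $\mathrm{Sp}_{2g}(\Z)$-translates of an open Siegel set, mapping onto $\cA_g$. Put $\cF=(-1,1)^{2g}\times\cF_G$ and $\cF^\sharp=q^{-1}(\cF)$.

\begin{thm}\label{Definable}
The surjection $\unif\colon\cF^\sharp\to\fA_g^\sharp$ is definable.
\end{thm}

\begin{proof}
The map $\cF\to\fA_g$ is definable by Peterzil--Starchenko \cite{PS}. The bundle $\cH$ has a regular connection with quasi-unipotent local monodromy, so its flat and algebraic definable structures agree \cite{BM}. Hence $y\mapsto[y,1]$ is definable on $\cF$. Now apply $\varepsilon$.
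\end{proof}

\section{Weakly special subvarieties of $\fA_g^\sharp$}\label{SecWS}

\subsection{Definition}\label{Types}
A \textbf{type} $\theta$ consists of
\begin{itemize}
\item a connected Shimura subdatum $(G,\cD)$ of $(\GSp_{2g},\HH_g)$;
\item a connected semisimple normal $\Q$-subgroup $G_N$ of $G$;
\item a $G$-submodule $V_N$ of $V$, and a vector $v_0\in V$.
\end{itemize}
As usual, $G^{\mathrm{ad}}$ has no compact $\Q$-factor. Let $N$ be the conjugate of $V_N\rtimes G_N$ by the translation $v_0$. We call $\theta$ \textbf{non-trivial} if $N\ne1$. There are countably many types, and $\Gamma$ permutes them.

Choose a $G$-submodule $V'\subset V^{G_N}$ with $V_N\oplus V'=V_N+V^{G_N}$, and put
\[
\cX_\theta=(v_0+V_{N,\R}+V'_\R)\times\cD .
\]
By \cite[Proposition~3.5]{GaoAPZ}, the weakly special subvarieties of $\fA_g$ are the images of the $N(\R)^+$-orbits in the spaces $\cX_\theta$.

Write $\fg=\Lie G=\fg_N\oplus\fg'$, where $\fg'$ is the centralizer of $\fg_N=\Lie G_N$. Let $p_N$ and $p'$ be the two projections. Let $\cD^\sharp$ be the set of $\nu\in\HH_g^\sharp\cap\fg_\C$ lying above $\cD$. By \S\ref{Splittings} it is an affine bundle of rank $\dim\cD$ over $\cD$, and it is open in a $G(\C)$-conjugacy class. The projections $p_N,p'$ give compatible decompositions $\cD=\cD_N\times\cD'$ and $\cD^\sharp=\cD_N^\sharp\times\cD'^\sharp$. Put
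\[
\cX^\sharp_\theta=(v_0+V_{N,\C}+V'_\C)\times\cD^\sharp .
\]
Fix a CM point $z\in\cD$ and define a retraction of $\cX_\theta^\sharp$ by
\begin{equation}\label{Retraction}
r(v_0+v_N+v',\nu)=(v_0+v',\;p_N\mu_z+p'\nu).
\end{equation}
Each fiber of $r$ is a closed semi-algebraic complex submanifold of $\cX^\sharp$, isomorphic to $V_{N,\C}\times\cD_N^\sharp$. It is connected, stable under $N(\R)^+$, and open in an $N(\C)$-orbit. Its image under $q$ is an $N(\R)^+$-orbit of half its dimension.

\begin{defn}
A subset of $\fA_g^\sharp$ is \textbf{weakly special} if it is the image of a non-empty fiber of $r$, for some type $\theta$.
\end{defn}

Points are weakly special. If $\nu\in\mt(B)_\C$ and $C$ is an abelian subvariety of $B$, then every translate of $C^\natural$ in $B^\natural\times\{\nu\}$ is weakly special: take for $G$ the Mumford--Tate group, $G_N=1$ and $V_N=H_1(C,\Q)$.

\begin{prop}\label{Algebraic}
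There is a subgroup $\Gamma_0\subset\Gamma$ preserving $\cX_\theta^\sharp$ such that $S=\Gamma_0\backslash\cX_\theta^\sharp$ is an algebraic variety and $j\colon S\to\fA_g^\sharp$ is a finite morphism. Moreover $r$ descends to a smooth morphism, with irreducible fibers, from $S$ onto a subvariety of $S$. In particular weakly special sets are irreducible subvarieties.
\end{prop}

\begin{proof}
Take arithmetic subgroups $\Gamma_1$ of $G_N$ and $\Gamma_2$ of the product of the other simple factors of $G$. Choose them inside $\Gamma_G$, preserving $\cD$, and fixing $v_0$ modulo $\Z^{2g}$. Let $\Gamma_0$ be the conjugate by $v_0$ of
\[
\big((V_N\cap\Z^{2g})\oplus(V'\cap\Z^{2g})\big)\rtimes(\Gamma_1\times\Gamma_2).
\]
Put $S_1=\Gamma_1\backslash\cD_N$ and $S_2=\Gamma_2\backslash\cD'$. Then $S$ is the fiber product over $S_1\times S_2$ of four spaces. Two are the universal vector extensions of the abelian schemes given by $V_N$ and $V'$. The other two come from the affine bundles $\Gamma_1\backslash\cD_N^\sharp\to S_1$ and $\Gamma_2\backslash\cD'^\sharp\to S_2$.

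These are all algebraic, compatibly with $j$, because variations of Hodge structure and their morphisms have algebraic de Rham realizations. The abelian scheme given by $V'$ comes from $S_2$. So $r$ is the projection to the two spaces over $S_2$, followed by a section. Finally $\Gamma_0\backslash\cX_\theta$ is finite over $\fA_g$, and $S$ is an affine subbundle of the pull-back of $\fA_g^\sharp$ to it. Hence $j$ is finite.
\end{proof}

\subsection{Ax--Lindemann}
For a subvariety $Y\subset\fA_g^\sharp$ and a type $\theta$, put
\[
\tilde Y_\theta=\{y\in q^{-1}(\cX_\theta)\mid N(\R)^+y\subset\unif^{-1}(Y)\}.
\]
This is a closed complex analytic subset of $\cX^\sharp$. A germ of holomorphic function on $N(\C)$ which vanishes on $N(\R)$ is zero. Therefore
\begin{equation}\label{Saturate}
y\in\tilde Y_\theta\cap\cX_\theta^\sharp\quad\Longrightarrow\quad r^{-1}(r(y))\subset\unif^{-1}(Y).
\end{equation}

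We use the Ax--Schanuel theorem of Bakker and Tsimerman for period torsors of admissible variations of mixed Hodge structure. In our setting it reads as follows.

\begin{thm}[\cite{BT}]\label{AS}
Let $T$ be a smooth irreducible variety over $\fA_g$, with connected algebraic monodromy group $N\subset P$. Let $U$ be a connected complex submanifold of a leaf of the pull-back of $\cP$ to $T$. If $\dim U^{\mathrm{Zar}}<\dim U+\dim N$, then the image of $U$ in $T$ lies in an irreducible subvariety with strictly smaller connected algebraic monodromy group.
\end{thm}

The next statement is the form of Ax--Lindemann that we need. Without the splittings it is due to Gao \cite[Theorem~1.3]{GaoEnlarged}.

\begin{prop}\label{AL}
Let $\Omega\subset\C^e$ be a ball and let $\gamma\colon\Omega\to\unif^{-1}(Y)$ be holomorphic and semi-algebraic. There is a type $\theta$ such that $\gamma(\Omega)\subset\tilde Y_\theta$ and $q\gamma(\Omega)$ lies in one $N(\R)^+$-orbit.
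\end{prop}

\begin{proof}
Choose $\theta$ and an $N(\R)^+$-orbit $\cW\subset\cX_\theta$ containing $q\gamma(\Omega)$, with $\dim\cW$ minimal. The group $\Gamma_N=\Gamma\cap N(\R)^+$ is Zariski dense in $N$ by Borel's density theorem. So, over the smooth variety $W=\Gamma_N\backslash\cW$, the Zariski closure of the leaf given by $\cW\times\{1\}$ is
\[
\cP_N=\Gamma_N\backslash(\cW\times N(\C)).
\]
The morphism $\beta$ maps $\cP_N$ equivariantly onto the $N(\C)$-orbit $\check\cW$ in which $\cW$ is open. Hence $\cP_N\to\check\cW$ is smooth of relative dimension $\dim N$.

The Zariski closure of the graph of $\gamma$ in $\C^e\times\check\cX^\sharp$ is irreducible of dimension $e$. Let $K$ be a smooth dense open subset of it lying above $\check\cW$. By analytic continuation we may shrink $\Omega$ so that the graph lies in $K$. The variety $Q=K\times_{\check\cW}\cP_N$ is smooth of pure dimension $e+\dim N$. Define
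\[
u\colon\Omega\times N(\R)^+\to Q,\qquad u(s,n)=\big((s,\gamma(s)),[nq\gamma(s),n]\big).
\]
Its image lies in one connected component $Q_0$, and $\varepsilon(u(s,n))=\unif(n\gamma(s))$.

The manifold $U=u(\Omega\times\{1\})$ lies in a leaf over $T=K\times W$. A subvariety of $\fA_g$ has the same connected algebraic monodromy group as the smallest weakly special subvariety containing it (\cite{Andre}, \cite[Theorem~8.1]{GaoAO}). So the minimality of $\cW$ excludes the conclusion of Theorem~\ref{AS}, and $U$ is Zariski dense in $Q_0$. Since $\varepsilon(U)\subset Y$, we get $\varepsilon(Q_0)\subset Y$, as required.
\end{proof}

Put
\[
\tilde Y=\cF^\sharp\cap\unif^{-1}(Y),\qquad
\tilde Y^+=\cF^\sharp\cap\bigcup_{\theta\text{ non-trivial}}\tilde Y_\theta .
\]
The following finiteness statement is modeled on those of Ullmo \cite{Ullmo} and Gao \cite[\S12]{GaoAO}.

\begin{prop}\label{Finite}
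The set $\tilde Y^+$ is definable. It is covered by finitely many of the $\tilde Y_\theta$ with $\theta$ non-trivial.
\end{prop}

\begin{proof}
We claim that $y\in\tilde Y$ lies in $\tilde Y^+$ if and only if there is a nilpotent $\xi\in\Lie P(\R)$ such that, for real $s$ near $0$, the path $e^{s\xi}y$ stays in $\tilde Y$ and has non-constant image under $q$. The condition is necessary, because $V_{N,\R}$ and the non-compact factors of $G_N(\R)^+$ are generated by unipotent one-parameter groups. It is sufficient by Proposition~\ref{AL}, applied with $s$ complex. By Theorem~\ref{Definable} the condition is definable.

So $\tilde Y^+$ is a finite union of connected real analytic cells \cite{DM}. By Baire's theorem each cell has a non-empty open subset inside one $\tilde Y_\theta$ with $\theta$ non-trivial. By analytic continuation the whole cell lies in that $\tilde Y_\theta$.
\end{proof}

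\section{Lifted orbits}\label{SecOrbit}

Fix an orbit datum $(A,\Lambda,\nu_A)$ with lifted orbit $\Sigma^\sharp$.

\subsection{First properties}

\begin{lemma}\label{Basic}
\begin{enumerate}
\item We have $\Lambda_B\cap F_B=0$ for every abelian variety $B$. Hence every finitely generated subgroup of $\Lambda_B$ is admissible.
\item An $A$-hybrid $B$ has a unique splitting $\nu_B$ such that $\nu_A\oplus\nu_B$ commutes with $\End(A\times B)$. We have $\nu_A\oplus\nu_B\in\mt(A\times B)_\C$. These splittings commute with all homomorphisms, and $\nu_B=\mu_B$ if $B$ is CM.
\item The map $q$ is injective on $\Sigma^\sharp$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $B_1\subset B$ be the sum of the images of $A$. Choose $f\colon B\to A^n$ with finite kernel on $B_1$. If $u\in\Lambda_B\cap F_B$, a positive multiple of $u$ lies in $B_1^\natural$ and is sent by $f$ to $(\End(A)\Lambda\cap F_A)^n=0$. So $u$ is a torsion point of $F_B$, and $u=0$. The last claim holds because $\Lambda_B$ is stable under $\End(B)$.

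(2) By Lemma~\ref{MT}, $\nu_A$ lifts to a splitting in $\mt(A\times B)_\C$. This gives existence. Any $\nu_B$ respects an isogeny decomposition into $B_1$ and a CM factor $B_2$. On $B_1$ it is determined by $\nu_A$. On $B_2$ it commutes with $\mu_{B_2}\in\End(B_2)\otimes\C$, so it equals $\mu_{B_2}$. The same argument applies when $B$ itself is CM. Functoriality follows by applying uniqueness to the factors of a product.

(3) This follows from (1) and (2).
\end{proof}

\begin{lemma}\label{Lift}
If $y\in\unif^{-1}(\Sigma^\sharp)$ and $q(y)\in\cX_\theta$, then $y\in\cX_\theta^\sharp$.
\end{lemma}

\begin{proof}
Write $y=(v,\nu)$ and $\unif(y)=(B,t^\natural,\nu_B)$. We have $\nu\in\mt(B)_\C\subset\fg_\C$. The Hodge substructure $V_N\oplus V'$ defines an abelian subvariety $C\subset B$. Subtract from $t^\natural$ the torsion point given by $v_0$, and project to $(B/C)^\natural$. The result lies in $\Lambda_{B/C}$. It is also the image of $v-v_\R$ in $F_{B/C}$. By Lemma~\ref{Basic}(1) it vanishes, so $v-v_\R\in V_{N,\C}\oplus V'_\C$.
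\end{proof}

\subsection{Slices}
The retraction $r$ changes the isogeny class of the abelian variety. We show that it does so in a controlled way.

\begin{prop}\label{Slice}
For every type $\theta$ there is an orbit datum whose lifted orbit contains $\unif(r(y))$ for all $y\in\cX_\theta^\sharp\cap\unif^{-1}(\Sigma^\sharp)$.
\end{prop}

\begin{proof}
\emph{The new datum.} Let $A_z$ be the CM abelian variety at the point $z$ of \eqref{Retraction}. Put $\fm_0=\mt(A\times A_z)$ and $\mu_0=\mu_{A\times A_z}$.

Consider the simple $\fm_0$-modules over $\Q$ of dimension at most $2g$ on which $\mu_0$ acts as an idempotent. There are finitely many of them. Indeed, such a module is determined by any simple constituent $M$ of its complexification. The semisimple algebra $[\fm_0,\fm_0]_\C$ has finitely many representations of bounded dimension. The action of the center on $M$ is determined by the linear form $\tr_M$. The $\Aut(\C)$-conjugates of $\mu_0$ act as idempotents, so $\tr_M$ takes values in $\{0,\dots,2g\}$ on them. By minimality of $\fm_0$ they span $\fm_{0,\C}$ modulo its derived algebra. This leaves finitely many choices for $\tr_M$.

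Keep those modules which are the rational homology of an abelian variety, with $\mu_0$ acting as its Hodge splitting. Let $A'$ be the product of one such abelian variety for each of them. Put $A_1=A\times A_z\times A'$, and let $\nu_1$ be the action of $\nu_A\oplus\mu_z\in\fm_{0,\C}$ on $H_1(A_1,\C)$. By Lemmas~\ref{MT} and~\ref{Basic}, $(A_1,\Lambda\times0,\nu_1)$ is an orbit datum. It has the same groups $\Lambda_B$ as the old one.

Now let $y=(v_0+v_N+v',\nu)$ be as in the statement. Let $B$ and $B_0$ be the abelian varieties at $y$ and $r(y)$. We check the three conditions of Definition~\ref{Datum}.

\emph{Condition (1).} Put $\fm=\mt(A\times A_z\times B)$. Let $\rho_z,\rho\colon\fm\to\fg$ be its actions on the homology of $A_z$ and $B$. Then
\[
\rho_0=p_N\rho_z+p'\rho
\]
is a representation of $\fm$ on $V$ which sends the Hodge splitting to $\mu_{B_0}$.

Let $\fk$ be the kernel of $\fm\to\fm_0$. Each simple factor of $B$ is killed by $\fk$ or by $[\fm,\fm]$. Hence $\fk$ is central, and $\rho([\xi_1,\xi_2])\rho(\eta)=0$ for $\xi_i\in\fm$ and $\eta\in\fk$. Write $\rho(\xi_i)=a_i+a_i'$ and $\rho(\eta)=c+c'$ in $\fg_N\oplus\fg'$. Since $c+c'$ commutes with $a_1$, the relation reads
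\[
[a_1,a_2(c+c')]+[a_1',a_2']\,c+[a_1',a_2']\,c'=0\quad\text{in }\End V.
\]
The first term lies in $[\fg_N,\End V]$. So does the second, because $c\in[\fg_N,\fg_N]$ and $\fg'$ commutes with $\fg_N$. The third term commutes with $\fg_N$. As $\fg_N$ is semisimple, the third term is zero. Since $\rho_z$ kills both $[\fm,\fm]$ and $\fk$, this says that
\[
\rho_0([\xi_1,\xi_2])\,\rho_0(\eta)=0.
\]
Thus $\fm$ acts commutatively on the submodule $\rho_0(\fk)V$, which is therefore a CM Hodge structure. The quotient $V/\rho_0(\fk)V$ is an $\fm_0$-module, and its simple constituents occur in $A'$. So $B_0$ is $A_1$-hybrid.

\emph{Condition (2).} Take a $G$-equivariant projector of $V$ onto $V'$ which kills $V_N$. Since $G_N$ acts trivially on $V'$, it is a morphism of Hodge structures $H_1(B,\Q)\to H_1(B_0,\Q)$. It sends $v_0+v_N+v'$ to $v_0+v'$ modulo $V$. Hence the point of $B_0^\natural$ given by $r(y)$ lies in $\Lambda_{B_0}$.

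\emph{Condition (3).} The splitting $\nu_A\oplus\mu_z\oplus\nu$ lies in $\fm_\C$. It acts on $H_1(A_1\times B_0,\C)$ as $\nu_1\oplus(p_N\mu_z+p'\nu)$. By Lemma~\ref{MT} this operator lies in $\mt(A_1\times B_0)_\C$, so it commutes with $\End(A_1\times B_0)$.
\end{proof}

\section{Diophantine estimate}\label{SecDioph}

\subsection{Preliminary}
We recall three known results. We write $h_F$ for the stable Faltings height. For a homomorphism $f$ of principally polarized abelian varieties put $\|f\|^2=\tr(f^\dagger f)$, where $f^\dagger$ is the adjoint. This number is invariant under $\Aut(\C)$, and $\|f\|$ bounds the operator norm of $f$ for the Hodge metrics.

\begin{thm}\label{MW}
Let $X$ be an abelian variety over a number field $L$. For a suitable $c=c(\dim X)$, the number $\Theta=c\max([L:\Q],h_F(X))^c$ has the following properties.
\begin{enumerate}
\item An abelian variety over $L$ which is geometrically isogenous to $X$ is so by an isogeny of degree at most $\Theta$.
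\item If $X$ is principally polarized, then $\End(X_{\Qb})\otimes\Q$ is spanned by endomorphisms of norm at most $\Theta$.
\item The torsion points of $X(L)$ have order at most $\Theta$.
\end{enumerate}
\end{thm}

For (1) see \cite{MWisog,GR}. Part (2) is the discriminant bound of \cite{MWend} combined with Minkowski's second theorem. For (3) see \cite{David} and \cite[Proposition~2.9]{RemondUnif}.

\begin{thm}\label{CM}
Let $Z$ be a principally polarized CM abelian variety whose moduli point has degree $e$ over $\Q$. For a suitable $c=c(\dim Z)$ we have $h_F(Z)\le ce^c$. Moreover the entries of a Siegel reduced period matrix of $Z$ have degree at most $c$ and multiplicative height at most $ce^c$.
\end{thm}

Indeed, Tsimerman \cite{Tsimerman} bounds the discriminant of the center of $\End(Z)$ polynomially in $e$. The period matrix is bounded in terms of this discriminant in \cite[Theorem~3.1]{PT}. So is $h_F(Z)$, by \cite[\S3]{Tsimerman} after an isogeny making the center a maximal order.

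\begin{thm}\label{Special}
Let $X$ be an abelian scheme over an integral variety $T$ over $\Q$, and let $\Delta$ be a finitely generated group of sections. There is a Zariski dense set of closed points of $T$ at which specialization is injective on $\Delta$ and bijective on geometric endomorphisms.
\end{thm}

This combines N\'eron's theorem \cite[\S11.1]{Serre} with that of Serre and Noot \cite{Noot}. If $T$ is written as a generically finite cover of an affine space, each property holds above all rational points outside a thin set.

\subsection{Galois orbit}
Replacing $A$ by an isogenous variety, we assume that it is principally polarized. Let $k\subset\C$ be a finitely generated field over which $\fA_g^\sharp$, $A$, its polarization and endomorphisms, $\nu_A$ and the points of $\Lambda$ are defined. The countable set $\Sigma^\sharp$ is stable under $\Aut(\C/k)$, so its points are algebraic over $k$. The group
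\[
\Lambda(k)=\Lambda_A\cap A^\natural(k)
\]
injects into $A(k)$. It is therefore finitely generated, by the Lang--N\'eron theorem.

For $t\in\Sigma^\sharp$ put $d=[k(t):k]$. We call a quantity \textbf{small} if it is at most $cd^c$ with $c$ independent of $t$.

Fix a basis of $H_1(A,\Z)$. For $0\le l\le8g$ and $z\in\HH_l$, let $Z_z$ be the corresponding abelian variety. Identify the integral homology of $A^g\times Z_z^g$ with $\Z^n$, and put $\nu(z)=\nu_A^{\oplus g}\oplus\mu_z^{\oplus g}$.

\begin{prop}\label{Galois}
Let $t\in\Sigma^\sharp$. There exist $l\le8g$ and $w\in H_1(A^g,\C)\subset\C^n$, lifting a point of $\Lambda(k)^g$, with the following property. For every $(v,\nu)\in\cF^\sharp$ above a conjugate of $t$ over $k$, there are an injective integer matrix $\alpha$, a vector $\lambda\in\Z^n$ and a point $z\in\HH_l$ of bounded degree, all of small height, such that
\begin{equation}\label{Param}
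\alpha v=w+\lambda,\qquad\alpha\nu=\nu(z)\alpha .
\end{equation}
\end{prop}

\begin{proof}
Write $t=(B,t^\natural,\nu_B)$.

\emph{Step 1: the CM part.} Let $C$ be the identity component of the common kernel of all homomorphisms $B\to A$. It is CM, it is defined over $k(t)$, and $\Hom(A,C)=0$. By Zarhin's trick $Z=(C\times C^\vee)^4$ has a principal polarization over $k(t)$. Put $l=\dim Z$. The moduli point of $Z$ lies in $k(t)\cap\Qb$, a number field of degree $O(d)$. So Theorem~\ref{CM} gives small bounds for $Z$ and all its conjugates.

\emph{Step 2: reduction to a number field.} By Theorem~\ref{Special} we can fix, independently of $t$, a place of $\overline k$ which is trivial on $\Qb$ and has the following properties. The residue field of $k$ is a number field, and $A$ has good reduction with the same endomorphisms.

The variety $X=A\times B\times Z$ has good reduction $X_0$, defined over a number field of degree $O(d)$. The simple factors of $X$ keep their endomorphism algebras and remain pairwise non-isogenous. Indeed this holds for the factors of $A$, the CM factors are constant, and a non-CM factor cannot become CM. Reduction is injective on torsion points, so $\End(X)\to\End(X_0)$ has torsion-free cokernel. It is therefore an isomorphism.

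The reduction of $B^8$ is isogenous to the product of $Z$ and an abelian variety from a fixed finite list. An isogeny $f$ changes $h_F$ by at most $\frac12\log\deg f$. So $h_F(X_0)$ is small by Theorem~\ref{MW}(1).

Let $k'$ be an extension of $k(t)$ of bounded degree over which $\End(X)$ is defined. By Theorem~\ref{MW}(2) and (3), $\End(X)\otimes\Q$ is spanned by endomorphisms of small norm, and the torsion points of $X(k')$ have small order.

\emph{Step 3: a homomorphism with rational value.} Every simple factor of $B$ occurs in $A\times Z$. So Step 2 gives a homomorphism $f\colon B\to A^g\times Z^g$ with finite kernel and small norm. Write $f(t^\natural)=(u,u')$. The point $u'$ is torsion, since $\Hom(A,Z)=0$. A positive multiple of $u$ is $k$-rational, so $\operatorname{Tr}_{k'/k}u-[k':k]u$ is torsion as well. Both torsion points are $k'$-rational. After multiplying $f$ by a small positive integer, we may therefore assume that
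\[
f(t^\natural)=(u,0),\qquad u\in\Lambda(k)^g .
\]
Let $w$ be a lift of $u$ such that $w_\R$ has coordinates in $[0,1)$.

\emph{Step 4: the conjugates.} Let $\sigma\in\Aut(\C/k)$, let $(v,\nu)\in\cF^\sharp$ lie above $t^\sigma$, and let $x\in\cF_G$ be the point below it. Let $z$ be a reduced period matrix of $Z^\sigma$, and let $\alpha$ be the matrix of $f^\sigma$. The homomorphism $f^\sigma$ sends $(t^\natural)^\sigma$ to the same point $(u,0)$. With Lemma~\ref{Basic}(2) this gives \eqref{Param} for some $\lambda\in\Z^n$.

Both $\|f^\sigma\|=\|f\|$ and the height of $z$ are small. So $|\alpha a|\le\Theta\|a\|_x$ for all $a\in V_\R$, with $\Theta$ small. Here $|\cdot|$ is the standard norm and $\|\cdot\|_x$ is the Hodge norm.

On a Siegel set, $\|\cdot\|_x^2$ is comparable to a diagonal form with coefficients $y_i^{\pm1}$. Hence there is an $R\ge1$ such that $\|a\|_x\ll R|a|$ for all $a$, while $\|a_0\|_x\ll R^{-1}$ for some non-zero $a_0\in\Z^{2g}$. From $|\alpha a_0|\ge1$ we get $R\ll\Theta$. So the entries of $\alpha$ are $O(\Theta^2)$. Finally, projecting \eqref{Param} along the Hodge filtration gives $\lambda=\alpha v_\R-w_\R$, which is small.
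\end{proof}

\begin{cor}\label{Bounded}
The points of $\Sigma^\sharp$ of degree at most $d_0$ over $k$ lie above finitely many $B\in\cA_g$. For each such $B$, their components $t^\natural$ generate a finitely generated subgroup of $\Lambda_B$.
\end{cor}

\begin{proof}
Only finitely many pairs $(\alpha,z)$ occur. Such a pair determines $\nu$, hence $B$, and a homomorphism $f$ with finite kernel. We have $t^\natural\in f^{-1}(\Lambda(k)^g\times0)$, which is a finitely generated group.
\end{proof}

\subsection{Application of Pila--Wilkie}
We use the following consequence of the counting theorem for families \cite[Theorem~3.6]{Pila}. Let $(R_w)$ be a definable family, and fix $\epsilon>0$ and a bound on degrees. Then the algebraic points of $R_w$ of height at most $H$ lie in $O(H^\epsilon)$ blocks contained in $R_w$, uniformly in $w$. A block is connected and locally semi-algebraic, so any two of its points are joined in it by a semi-algebraic path.

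\begin{prop}\label{Count}
Let $Y$ be a subvariety of $\fA_g^\sharp$. There is a $d_0$ with the following property. If $t\in\Sigma^\sharp$ and all conjugates of $t$ over $k$ lie in $Y\setminus\unif(\tilde Y^+)$, then $[k(t):k]\le d_0$.
\end{prop}

\begin{proof}
We may fix $l$. For $w\in\C^n$, let $R_w$ be the set of triples $(\alpha,\lambda,z)$, with $\alpha$ real and injective, $\lambda\in\R^n$ and $z\in\HH_l$, for which \eqref{Param} has a solution $(v,\nu)\in\tilde Y\setminus\tilde Y^+$. By Proposition~\ref{Finite} this is a definable family. The solution is given by the continuous semi-algebraic map
\[
\phi(\alpha,\lambda,z)=\big(\alpha^+(w+\lambda),\;\alpha^+\nu(z)\alpha\big),\qquad\alpha^+=(\alpha^{\mathsf T}\alpha)^{-1}\alpha^{\mathsf T}.
\]

We claim that $q\phi$ is constant on every block of $R_w$. Otherwise $\tilde Y\setminus\tilde Y^+$ contains a semi-algebraic path on which $q$ is not constant. On some open interval this path is real analytic and $q$ is still not constant on it. Near a point of this interval the path extends to a holomorphic semi-algebraic map from a disc to $\unif^{-1}(Y)$. By Proposition~\ref{AL} the path meets $\tilde Y^+$, a contradiction.

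By Lemma~\ref{Basic}(3) the $d$ conjugates of $t$ have distinct images in $\fA_g$. By Proposition~\ref{Galois} they come from points of a single set $R_w$, of bounded degree and height at most $cd^c$. No two of these points share a block. Taking $\epsilon=1/(2c)$ gives $d\ll d^{1/2}$.
\end{proof}

\section{The case of a single fiber}\label{SecFiber}

\begin{thm}\label{Fiber}
Let $B$ be a complex abelian variety and let $\Lambda\subset B^\natural$ be admissible. If $Y\subset B^\natural$ is an irreducible subvariety and $Y\cap\Lambda$ is Zariski dense in $Y$, then $Y$ is a translate of $C^\natural$ for an abelian subvariety $C\subset B$.
\end{thm}

Mordell--Lang problems for vector extensions were raised by Ghioca, Hu, Scanlon and Zannier \cite{GHSZ}, who settled extensions of an elliptic curve by $\mathbb G_a$. We know of no published proof of Theorem~\ref{Fiber}, so we give one. We use the difference maps of Vojta and Faltings \cite{Faltings}, with extra positivity taken from the divisor at infinity.

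\subsection{Positivity}
Assume that $B\neq0$ is defined over $\Qb$, and put $E=B^\natural$. Let $p\colon\overline E\to B$ be the projective completion of the affine bundle $E\to B$. Its boundary is $D=B\times\PP(F_B)$, and $\cO(D)|_D$ is the pull-back of $\cO(1)$ from $\PP(F_B)$. So $D$ is nef and relatively ample. The translations of $E$ extend to $\overline E$ and preserve $D$.

\begin{lemma}\label{Shadow}
Let $X\subset\overline E$ be an irreducible subvariety meeting $E$. Let $C\subset B$ be an abelian subvariety such that $X$ is not stable under $C^\natural$. Then there is an irreducible subvariety $S\subset B$, not stable under $C$, such that
\begin{equation}\label{Effective}
p_*(D^{\dim X-\dim S}\cdot X)-[S]\quad\text{is the class of an effective cycle.}
\end{equation}
\end{lemma}

\begin{proof}
Since $D$ is relatively ample, $S=p(X)$ satisfies \eqref{Effective}. So we may assume that $p(X)$ is stable under $C$. Put $e=\dim X-\dim p(X)$, and let $F'\subset F_B$ be a general subspace of codimension $e$. The intersection $X'=X\cap(B\times\PP(F'))$ is empty or of pure dimension $\dim p(X)-1$. A positive combination of its components represents $D^{e+1}\cdot X$.

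As $\cO(D)|_D$ is globally generated and relatively ample, the image under $p$ of each component of $X'$ satisfies \eqref{Effective}. Suppose that all these images are stable under $C$. Then
\[
U=p(X)^{\mathrm{sm}}\setminus p(X')
\]
is non-empty and stable under $C$. Let $E_U$ and $X_U$ be the parts of $E$ and $X\cap E$ above $U$. Above $U$, the variety $X$ misses the center $B\times\PP(F')$ of the linear projection. So $X_U\to E_U/F'$ is finite, and it is surjective by dimension.

Consider the finite surjection $X_U\times_{E_U/F'}E_U\to E_U$ of irreducible varieties. Its target is smooth. For a linear form $\ell$ on $F'$, let $f_\ell$ be the norm of the function $(x,y)\mapsto\ell(y-x)$. It is regular on $E_U$. It vanishes at $y$ exactly when $\ell(y-x)=0$ for one of the finitely many $x\in X_U\cap(y+F')$. Hence the common zero set of all the $f_\ell$ is $X_U$.

But $E_U$ is a union of translates of $C^\natural$, and each $f_\ell$ is constant on each of them. So $X$ is stable under $C^\natural$, a contradiction.
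\end{proof}

Choose a symmetric very ample bundle $H$ on $B$, giving a projectively normal embedding, such that $L=\cO(D)\otimes p^*H$ is very ample. Put $m=\dim B+2$, and read indices modulo $m$. For positive integers $b_1,\dots,b_m$ put $a_i=b_i^2$, and define
\[
\delta_i^\pm\colon\overline E^m\to B,\qquad x\mapsto b_ip(x_i)\pm b_{i+1}p(x_{i+1}).
\]
With subscripts denoting pull-backs from the factors, put
\[
\cM_a=\bigotimes_i\Big((\delta_i^-)^*H\otimes\cO(4a_iD_i)\Big),\qquad\cN_a=\bigotimes_iL_i^{a_i}.
\]
The bundle $\cM_a$ is nef. The theorem of the cube gives
\begin{equation}\label{Cube}
\cN_a^4\otimes\cM_a^{-1}\simeq\bigotimes_i(\delta_i^+)^*H .
\end{equation}

\begin{lemma}\label{Positive}
Let $X_1,\dots,X_m\subset\overline E$ be irreducible subvarieties meeting $E$, none of which is stable under any $C^\natural$ with $C\ne0$. Put $X=\prod X_i$. Then
\[
\cM_a^{\dim X}\cdot X\ge\prod_ia_i^{\dim X_i}.
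\]
\end{lemma}

\begin{proof}
Consider the ring automorphism of $H^*(\overline E,\Q)^{\otimes m}$ which multiplies the degree $s$ part of the $i$-th factor by $b_i^s$. It sends $c_1(\cM_{(1,\dots,1)})$ to $c_1(\cM_a)$. So it suffices to show that the intersection number is positive when all $b_i=1$.

We choose successively subvarieties $S_i\subset B$ satisfying \eqref{Effective} for $X_i$, and smooth points $s_i\in S_i$. Put $T_0=\Lie B$ and $T_i=T_{i-1}\cap T_{s_i}S_i$. If $T_{i-1}=0$, take $S_i=p(X_i)$. Otherwise pick $0\ne\xi\in T_{i-1}$, let $C$ be the Zariski closure of $\exp(\C\xi)$, and take $S_i$ from Lemma~\ref{Shadow}. As $S_i$ is not stable under $C$, we can choose $s_i$ with $\xi\notin T_{s_i}S_i$.

It follows that $T_m=0$. So $(\delta_i^-)_i$ is generically finite on $\prod S_i$, and the nef class $\Delta=\sum(\delta_i^-)^*H$ has positive top self-intersection there. All classes involved are nef. Using \eqref{Effective} and the projection formula, we get
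\[
\cM_a^{\dim X}\cdot X\ \ge\ \Delta^{\sum\dim S_i}\cdot\prod_iD_i^{\dim X_i-\dim S_i}\cdot X\ \ge\ \Delta^{\sum\dim S_i}\cdot\prod_iS_i\ >\ 0.\qedhere
\]
\end{proof}

\subsection{Vojta's inequality}
We need a special case of R\'emond's generalized Vojta inequality \cite{Remond}; see also \cite[Theorem~1.1]{DillVojta}.

\begin{thm}\label{Vojta}
Let $X\subset\PP^s_{\Qb}$ be an irreducible subvariety of positive dimension, let $L=\cO(1)$, and let $h$ be the logarithmic Weil height. Fix $m\ge2$ and $M,\delta\ge1$. There is a $c>0$ with the following property.

Let $a\in\Z_{>0}^m$, $\cN_a=\bigotimes L_i^{a_i}$ and $x\in X^m(\Qb)$. Let $\cM$ be a nef line bundle on $X^m$, with a section $\sigma$ not vanishing at $x$. Let $Z=(Z_1,\dots,Z_M)$ be sections generating $\cN_a^4\otimes\cM^{-1}$. Assume that
\begin{enumerate}
\item the $\sigma Z_j$ are given by forms of multidegree $4a$, whose family of coefficients has height at most $\delta\sum a_i$;
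\item $\cM^{\sum\dim X_i}\cdot\prod X_i\ge\prod a_i^{\dim X_i}$ for all irreducible subvarieties $X_i\subset X$ with $x_i\in X_i$;
\item $a_i\ge ca_{i+1}$ for $i<m$, and $h(x_i)\ge c$ for all $i$.
\end{enumerate}
Then
\[
\sum a_ih(x_i)\le c\Big(4\sum a_ih(x_i)-h(Z(x))\Big).
\]
\end{thm}

In the notation of these references this is the case $\cX=X^m$, $\cP=\cN_a^4$, $t_1=t_2=4$, $\theta=1$, $\omega=0$, with the open set $\{\sigma\neq0\}$. Their explicit constants do not depend on this open set.

For a subvariety $Y\subset E$, let $Y^u$ be the union of all translates of groups $C^\natural$, with $C\ne0$, that are contained in $Y$.

\begin{prop}\label{Mordellic}
Let $Y\subset E$ be irreducible and defined over $\Qb$, and let $\Lambda\subset E(\Qb)$ be admissible. Then $(Y\setminus Y^u)\cap\Lambda$ is finite.
\end{prop}

\begin{proof}
Let $(e_j)$ be a basis of $H^0(B,H)$ and let $s_D$ be the canonical section of $\cO(D)$. Embed $\overline E$ by a basis of $H^0(\overline E,L)$ containing the $s_De_j$. Let $X$ be the closure of $Y$.

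Let $\hat h$ be the N\'eron--Tate height of $H$. Since $p$ is injective on $\Lambda$, the formula $|x|^2=\hat h(p(x))$ defines a Euclidean norm on $\Lambda\otimes\R$. The function $h-\hat h\circ p$ is a Weil height for $D$. Translation by a generator of $\Lambda$ preserves $D$, so it changes this function by $O(1)$. Therefore
\begin{equation}\label{Height}
h(x)=|x|^2+O(|x|+1)\qquad(x\in\Lambda).
\end{equation}

Suppose that $(Y\setminus Y^u)\cap\Lambda$ is infinite. By compactness it contains a sequence of points $x$, with integers $n(x)\to\infty$, such that $2^{-n(x)}x$ tends to some $\xi\ne0$ in $\Lambda\otimes\R$. Take $x_1,\dots,x_m$ in this sequence and write $n_i=n(x_i)$. Choose them with $n_1$ and all $n_{i+1}-n_i$ for $i<m$ large, and put $b_i=2^{n_m-n_i}$. We apply Theorem~\ref{Vojta} to $\cM_a$. Condition (3) holds by construction, and condition (2) by Lemma~\ref{Positive}.

Take $\sigma=\prod_i(\delta_i^-)^*e_{j_i}\cdot s_{D_i}^{4a_i}$, with the $j_i$ chosen so that $\sigma(x)\ne0$. Using \eqref{Cube}, let $Z$ be the family of all products $\prod_i(\delta_i^+)^*e_{l_i}$. Its size does not depend on $a$.

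By projective normality, the sections $e_j(y-y')e_l(y+y')$ are given by fixed forms of bidegree $(2,2)$, and the sections $[2]^*e_j$ by fixed quartic forms. The $n$-fold composite of the latter has degree $4^n$ and height $O(4^n)$. Substituting, we see that
\[
(\delta_i^-)^*e_j\cdot(\delta_i^+)^*e_l\cdot s_{D_i}^{2a_i}s_{D_{i+1}}^{2a_{i+1}}
\]
is a form of bidegree $(2a_i,2a_{i+1})$ in the coordinates $s_De_j$. The family of these forms has height $O(a_i+a_{i+1})$. Taking the product over $i$ gives condition (1), with $\delta$ independent of $a$ and $x$.

Now let $n_1\to\infty$. We have $b_ix_i=2^{n_m}(\xi+o(1))$. So \eqref{Height} gives
\[
\sum a_ih(x_i)=4^{n_m}\big(m|\xi|^2+o(1)\big),
\]
while
\[
h(Z(x))=\sum_i|b_ix_i+b_{i+1}x_{i+1}|^2+O(1)=4^{n_m}\big(4m|\xi|^2+o(1)\big).
\]
Theorem~\ref{Vojta} yields $m|\xi|^2\le o(1)$, which is absurd.
\end{proof}

\subsection{Proof of Theorem~\ref{Fiber}}
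Assume first that $B$ and $\Lambda$ are defined over $\Qb$. Then so is $Y$. We use induction on $\dim B$, and may assume that $\dim Y>0$. By Proposition~\ref{Mordellic}, $Y^u$ is Zariski dense in $Y$.

A connected algebraic subgroup of $E$ with image $C\subset B$ contains the torsion of $C^\natural$, and hence $C^\natural$ itself. So $y\in Y^u$ if and only if $y+\exp(\C\xi)\subset Y$ for some $\xi\in\Lie E\setminus F_B$. This inclusion is a Zariski closed condition on $(y,\xi)$: it says that all iterated derivatives along $\xi$ of the local equations of $Y$ vanish at $y$. Thus $Y^u$ is constructible, and it contains a dense open subset of $Y$.

On the other hand, $Y^u$ is the countable union of the closed sets $\{y\mid y+C^\natural\subset Y\}$ with $C\neq 0$. As $\C$ is uncountable, one of them is $Y$. We pass to $(B/C)^\natural$, where the image of $\Lambda$ is admissible by Lemma~\ref{Basic}(1), and conclude by induction.

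Now consider the general case. We may assume that $\Lambda$ is stable under $\End(B)$ and, after a translation, that $0\in Y$. Let $C$ be the abelian subvariety generated by the image of $Y$. By Lemma~\ref{Basic}(1) for $B/C$ we have $Y\cap\Lambda\subset C^\natural$, and $\Lambda\cap C^\natural\subset\Lambda_C$. So we may assume that $C=B$, again with $\Lambda$ stable under $\End(B)$. We must show that $Y=B^\natural$.

Suppose not, and spread out all the data over a variety over $\Q$. Theorem~\ref{Special} gives a specialization $(B_0,\Lambda_0,Y_0)$ over $\Qb$ such that $Y_0\ne B_0^\natural$, $\End(B_0)=\End(B)$, and $\Lambda\to B_0$ is injective. In particular $\Lambda_0$ is admissible.

By the case already proved, $Y_0\cap\Lambda_0$ is covered by finitely many translates of groups $C_0^\natural$ with $C_0\ne B_0$. Each $C_0$ is killed by a non-zero endomorphism. By injectivity, $Y\cap\Lambda$ is covered by finitely many fibers of non-zero elements of $\End(B)$. As $Y$ is irreducible and contains $0$, it lies in the kernel of one of them. This contradicts $C=B$.\qed

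\section{End of the proof}\label{SecEnd}

\begin{proof}[Proof of Theorem~\ref{Main}]
We use induction on $\dim Y$, for all orbit data at once. Points are weakly special, so let $\dim Y>0$. For a type $\theta$ put $\Sigma_\theta=\Sigma^\sharp\cap\unif(\tilde Y_\theta)$.

\medskip
\noindent\fbox{\textit{Case i}} \emph{No $\Sigma_\theta$ with $\theta$ non-trivial is Zariski dense in $Y$.}

By Proposition~\ref{Finite}, $\Sigma^\sharp\cap\unif(\tilde Y^+)$ lies in a proper closed subset $Y_1$ of $Y$. Choose the field $k$ of \S\ref{SecDioph} so that $Y$ and $Y_1$ are defined over it. The set $\Sigma^\sharp\cap(Y\setminus Y_1)$ is dense in $Y$ and stable under $\Aut(\C/k)$. By Proposition~\ref{Count} its points have bounded degree.

By Corollary~\ref{Bounded} and irreducibility, $Y$ lies in a single $B^\natural\times\{\nu_B\}$ and meets a finitely generated subgroup of $\Lambda_B$ in a dense set. This subgroup is admissible. By Theorem~\ref{Fiber}, $Y$ is a translate of some $C^\natural$. Since $\nu_B\in\mt(B)_\C$, it is weakly special.

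\medskip
\noindent\fbox{\textit{Case ii}} \emph{Some $\Sigma_\theta$ with $\theta$ non-trivial is Zariski dense in $Y$.}

Put $\tilde\Xi=\tilde Y_\theta\cap\unif^{-1}(\Sigma^\sharp)$. By Lemma~\ref{Lift} it lies in $\cX_\theta^\sharp$. Let $S$, $j$ and $r$ be as in Proposition~\ref{Algebraic}, and let $\Xi\subset S$ be the image of $\tilde\Xi$. By \eqref{Saturate},
\[
\Sigma_\theta\subset j\big(r^{-1}(r(\Xi))\big)\subset Y .
\]
The map $r$ is open onto its image and $j$ is finite. Taking closures, we find an irreducible component $Y'$ of the closure of $r(\Xi)$ with
\[
Y=j(r^{-1}(Y')).
\]
The fibers of $r$ have positive dimension, so $\dim j(Y')<\dim Y$. By Proposition~\ref{Slice}, $j(Y')$ meets a lifted orbit in a dense set. By induction $j(Y')$ is weakly special.

Choose $y\in\tilde\Xi$ such that $r(y)$ lies above $Y'$. Let $\tilde Y'$ be an analytic irreducible component, through $r(y)$, of the preimage of $Y'$ in $r(\cX_\theta^\sharp)$. For dimension reasons it is a component of $\unif^{-1}(j(Y'))$, and hence a fiber of the retraction of some type. So $\tilde Y'$ is a semi-algebraic complex manifold with $\dim\tilde Y'=2\dim q(\tilde Y')$.

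The same then holds for
\[
r^{-1}(\tilde Y')\simeq V_{N,\C}\times\cD_N^\sharp\times\tilde Y',
\]
whose image under $q$ is $V_{N,\R}\times\cD_N\times q(\tilde Y')$. This connected manifold contains $y$, lies in $\unif^{-1}(Y)$, and has dimension $\dim Y$.

Apply Proposition~\ref{AL} to a chart of it around $y$. We get a type $\theta_1$ with $y\in\tilde Y_{\theta_1}$, whose orbit through $q(y)$ has dimension at least $\frac12\dim Y$. By Lemma~\ref{Lift} we have $y\in\cX^\sharp_{\theta_1}$. By \eqref{Saturate}, $Y$ contains a weakly special subvariety of dimension at least $\dim Y$. So $Y$ is weakly special.
\end{proof}

\section{Variants of the main theorem}\label{SecVariants}

We first specialize to the lift given by $\kappa$.

\begin{proof}[Proof of Theorem~\ref{MainNearly}]
Let $\Sigma$ be the hybrid orbit of $(A,\Lambda)$, and let $Y=\kappa^{-1}(Y^\sharp)$. Lift $\Lambda$ to the maximal compact subgroup of $A^\natural$, and take $\nu_A=\mu_A$. The maximal compact subgroup of any $B^\natural$ contains the torsion and maps isomorphically to $B$, and homomorphisms respect these subgroups. So we obtain an orbit datum, with $\Sigma^\sharp=\kappa(\Sigma)$.

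By Theorem~\ref{Main}, each irreducible component $W^\sharp$ of the Zariski closure of $Y^\sharp\cap\kappa(\Sigma)$ is weakly special. It is the image of a fiber of some $r$, and this fiber contains a point $\kappa(y)$ with $y\in\cX_\theta$. By equivariance the fiber contains $\kappa(N(\R)^+y)$. Hence the weakly special subvariety $W=q(W^\sharp)$ satisfies $\kappa(W)\subset Y^\sharp$, that is, $W\subset Y$. These finitely many $W$ cover $Y\cap\Sigma$.
\end{proof}

\begin{cor}
An irreducible complex subvariety of $\fA_g$ which meets a hybrid orbit in a Zariski dense set is weakly special. In particular Conjecture~\ref{APZ} holds.
\end{cor}

\begin{proof}
Apply Theorem~\ref{MainNearly} with $Y^\sharp=q^{-1}(Y)$.
\end{proof}

Finally, the hypothesis on $\Lambda$ in Theorem~\ref{Main} is best possible.

\begin{prop}
Let $A$ be principally polarized of dimension $g$. Let $\Lambda\subset A^\natural$ be any finitely generated subgroup, let $\nu_A\in\mt(A)_\C$ be a splitting, and define $\Sigma^\sharp$ as in Definition~\ref{Datum}. The conclusion of Theorem~\ref{Main} holds for all $Y$ if and only if $\Lambda$ is admissible.
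\end{prop}

\begin{proof}
One direction is Theorem~\ref{Main}. Conversely, let $0\ne w\in\End(A)\Lambda\cap F_A$. Then $\Sigma^\sharp$ contains $\Q w\times\{\nu_A\}$, which is Zariski dense in a line. This line is not weakly special, because weakly special subvarieties of $\fA_g^\sharp$ have even dimension.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).

\bibitem{BM} B.~Bakker and S.~Mullane, \emph{Definable structures on flat bundles}, Bull. Lond. Math. Soc. \textbf{55} (2023).

\bibitem{BT} B.~Bakker and J.~Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, Forum Math. Sigma \textbf{13} (2025).

\bibitem{Brion} M.~Brion, \emph{Anti-affine algebraic groups}, J. Algebra \textbf{321} (2009).

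\bibitem{David} S.~David, \emph{Minorations de hauteurs sur les vari\'et\'es ab\'eliennes}, Bull. Soc. Math. France \textbf{121} (1993).

\bibitem{Deligne} P.~Deligne, \emph{Th\'eorie de Hodge III}, Publ. Math. IH\'ES \textbf{44} (1974).

\bibitem{DillVojta} G.~Dill, \emph{Generalized Vojta--R\'emond inequality}, Int. J. Number Theory \textbf{16} (2020).

\bibitem{DillCurves} G.~Dill, \emph{Unlikely intersections between isogeny orbits and curves}, J. Eur. Math. Soc. \textbf{23} (2021).

\bibitem{DM} L.~van den Dries and C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994).

\bibitem{Faltings} G.~Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991).

\bibitem{GaoAPZ} Z.~Gao, \emph{A special point problem of Andr\'e--Pink--Zannier in the universal family of abelian varieties}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017); arXiv:1407.5578.

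\bibitem{GaoAO} Z.~Gao, \emph{Towards the Andr\'e--Oort conjecture for mixed Shimura varieties: the Ax--Lindemann theorem and lower bounds for Galois orbits of special points}, J. Reine Angew. Math. \textbf{732} (2017).

\bibitem{GaoEnlarged} Z.~Gao, \emph{Enlarged mixed Shimura varieties, bi-algebraic system and some Ax type transcendental results}, Forum Math. Sigma \textbf{7} (2019); arXiv:1607.07843.

\bibitem{GR} \'E.~Gaudron and G.~R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. \textbf{163} (2014).

\bibitem{GHSZ} D.~Ghioca, F.~Hu, T.~Scanlon and U.~Zannier, \emph{A variant of the Mordell--Lang conjecture}, Math. Res. Lett. \textbf{26} (2019); arXiv:1804.10561.

\bibitem{JS} G.~Jones and H.~Schmidt, \emph{A Manin--Mumford theorem for the maximal compact subgroup of a universal vectorial extension of a product of elliptic curves}, arXiv:1801.04236.

\bibitem{MWisog} D.~Masser and G.~W\"ustholz, \emph{Isogeny estimates for abelian varieties, and finiteness theorems}, Ann. of Math. \textbf{137} (1993).

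\bibitem{MWend} D.~Masser and G.~W\"ustholz, \emph{Endomorphism estimates for abelian varieties}, Math. Z. \textbf{215} (1994).

\bibitem{Noot} R.~Noot, \emph{Abelian varieties---Galois representation and properties of ordinary reduction}, Compositio Math. \textbf{97} (1995).

\bibitem{Orr} M.~Orr, \emph{Families of abelian varieties with many isogenous fibres}, J. Reine Angew. Math. \textbf{705} (2015).

\bibitem{PS} Y.~Peterzil and S.~Starchenko, \emph{Definability of restricted theta functions and families of abelian varieties}, Duke Math. J. \textbf{162} (2013).

\bibitem{Pila} J.~Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\C^n$}, Ann. of Math. \textbf{173} (2011).

\bibitem{PT} J.~Pila and J.~Tsimerman, \emph{The Andr\'e--Oort conjecture for the moduli space of abelian surfaces}, Compos. Math. \textbf{149} (2013).

\bibitem{Pink} R.~Pink, \emph{A combination of the conjectures of Mordell--Lang and Andr\'e--Oort}, in: Geometric methods in algebra and number theory, Progr. Math. \textbf{235}, Birkh\"auser, 2005.

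\bibitem{Remond} G.~R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee}, Bull. Soc. Math. France \textbf{133} (2005).

\bibitem{RemondUnif} G.~R\'emond, \emph{Conjectures uniformes sur les vari\'et\'es ab\'eliennes}, Q. J. Math. \textbf{69} (2018).

\bibitem{Richard} R.~Richard, \emph{Pink and mixed Hybrid Conjecture for $\mathcal A_g$}, arXiv:2612.15064.

\bibitem{RY} R.~Richard and A.~Yafaev, \emph{Generalised Andr\'e--Pink--Zannier conjecture for Shimura varieties of abelian type}, arXiv:2111.11216.

\bibitem{RYmixed} R.~Richard and A.~Yafaev, \emph{Hybrid Conjecture in a mixed Shimura variety}, arXiv:2604.23376.

\bibitem{Serre} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem{Spence} H.~Spence, \emph{Ax--Lindemann and Andr\'e--Oort for a nonholomorphic modular function}, preprint, 2016.

\bibitem{Tsimerman} J.~Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal A_g$}, Ann. of Math. \textbf{187} (2018).

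\bibitem{Ullmo} E.~Ullmo, \emph{Applications du th\'eor\`eme d'Ax--Lindemann hyperbolique}, Compos. Math. \textbf{150} (2014).

\end{thebibliography}

\end{document}
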